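# On generalized Seiberg–Witten equations with arbitrary structure group: uniform Hölder estimates and convergence to Fueter sections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Seiberg–Witten equations attached to an arbitrary quaternionic representation of a compact connected Lie group, on closed manifolds of dimension three and four. Along any sequence of solutions with unbounded spinors, the normalized spinors subconverge, modulo the group and without loss of energy, to a Hölder continuous Fueter section. In dimension three the solutions themselves satisfy uniform Hölder bounds. For flat complex connections, and for the Vafa–Witten, Kapustin–Witten and ADHM$_{1,k}$ equations in every rank, the limit is a multivalued harmonic section whose singular set has codimension at least two.

## 1. Introduction

Many equations of gauge theory couple a connection to a harmonic spinor through a quadratic moment map. In contrast with the classical Seiberg–Witten equation, they usually give no a priori bound on the spinor. Any attempt to count their solutions must therefore describe the sequences along which the spinor diverges. The expected answer [DW, Hay, WZ] is that the normalized spinors converge to a *Fueter section* of a bundle of hyperkähler quotients. This has been proved for a short list of groups and representations, reviewed in Subsection 1.2. Here we prove it for all of them.

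Let $m\in\{3,4\}$. The *algebraic data* are:

- a compact connected Lie group $\hat G$ with an invariant inner product, a closed connected normal subgroup $G$, and a homomorphism $\hat G/G\to SO(m)$;
- orthogonal representations $V,V'$ of $\hat G$ of equal dimension;
- an equivariant linear map $\gamma:\mathbb R^m\to \operatorname{Hom}(V,V')$ with $\gamma(x)^*\gamma(x)=|x|^2$.

The operators $J_{ik}=\gamma_i^*\gamma_k-\delta_{ik}$ are skew, commute with $G$, and satisfy $J_{ki}=-J_{ik}$. If $m=4$ we require the 2-form $(J_{ik})$ to be self-dual. Then $V$ is a quaternionic representation of $G$, and every such representation arises in this way. The moment map $\mu:V\to\Lambda^2\mathbb R^m\otimes\mathfrak g$ is given by
$$\langle\mu_{ik}(p),\xi\rangle=\langle J_{ik}p,\xi p\rangle,\qquad \xi\in\mathfrak g .$$

The *geometric data* are a closed connected oriented Riemannian $m$-manifold $M$, a principal $\hat G$-bundle $P$ inducing its oriented frame bundle, and a connection on $P/G$ inducing the Levi-Civita connection. The unknowns are a lift $A$ of this connection to $P$ and a section $\Phi$ of $P\times_{\hat G}V$. Let $F_A$ be the $\mathfrak g$-component of the curvature. Let $F_A^+$ be its self-dual part if $m=4$, and $F_A^+=F_A$ if $m=3$. The equations are
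$$D_A\Phi:=\sum_i\gamma_i\nabla_{A,i}\Phi=0,\qquad F_A^+=\mu(\Phi).\tag{1.1}$$
Setting $\beta=\|\Phi\|_{L^2}^2$ and normalizing $\Phi$, we obtain
$$D_A\Phi=0,\qquad F_A^+=\beta\mu(\Phi),\qquad\|\Phi\|_{L^2}=1.\tag{1.2}$$
By the Weitzenböck formula, $\Phi$ solves the singularly perturbed system
$$-\nabla_A^*\nabla_A\Phi=\tfrac\beta4\operatorname{grad}W(\Phi)+\mathcal R\Phi,\qquad W=|\mu|^2,\tag{1.3}$$
where the endomorphism $\mathcal R$ depends only on the data.

As $\beta\to\infty$, the class $[\Phi]$ of $\Phi$ modulo $G$ is forced into the bundle $\mathbf X$ with fibre $X=\mu^{-1}(0)/G$. The cone $X$ is partitioned by orbit type into hyperkähler manifolds [DS], which we call strata. The tangent space of a stratum at $Gq$ is identified with a $J$-invariant subspace of $(\mathfrak gq)^\perp$. For a section $u$ with values in a stratum, the Fueter equation is
$$\sum_i\gamma_i\nabla_iu=0.\tag{1.4}$$

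Three questions arise.

1. Does $[\Phi]$ have a modulus of continuity independent of $\beta$?
2. Does $[\Phi]$ converge, with its energy, to a continuous solution of (1.4)?
3. How large is the singular set of the limit?

### 1.1. Main results

We write $\mathsf d(p,q)=\operatorname{dist}(p,Gq)$ for the distance in $V/G$, and
$$\mathbf e=|\nabla_A\Phi|^2+\beta|\mu(\Phi)|^2$$
for the energy density. Nearby fibres are compared in the charts described at the end of this section.

**Theorem 1.1 (Uniform Hölder bounds).** *Let $m=3$. There are $\alpha>0$, depending only on the algebraic data, and $C$, depending also on the geometric data, such that every solution of (1.2), for every $\beta>0$, satisfies*
$$\int_{B_r(x)}\mathbf e\le Cr^{1+2\alpha},\qquad \mathsf d(\Phi(x),\Phi(y))\le C|x-y|^\alpha .$$

**Theorem 1.2 (Compactness).** *Let $m\in\{3,4\}$, and let $(A_n,\Phi_n)$ solve (1.2) with $\beta_n\to\infty$. Along a subsequence, there is a section $u$ of $\mathbf X$ with $\|u\|_{L^2}=1$ and the following properties.*

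*(i) The section $u$ is $\alpha$-Hölder continuous, with $\alpha>0$ depending only on the algebraic data. Moreover $[\Phi_n]\to u$ in $L^p$ for all $p<\infty$, and uniformly if $m=3$.*

*(ii) At almost every point, $u$ has an approximate covariant derivative $\nabla u$ tangent to its stratum. Modulo the pointwise action of $G$, we have $(\Phi_n,\nabla_{A_n}\Phi_n)\to(u,\nabla u)$ strongly in $L^2$, and*
$$\int_M\beta_n|\mu(\Phi_n)|^2+\beta_n^{-1}|F_{A_n}|^2\to0 .$$

*(iii) Equation (1.4) holds almost everywhere. The set $Z$ of points near which the orbit type of $u$ is not constant is closed and nowhere dense. On $M\setminus Z$, $u$ is a smooth Fueter section.*

Let $\mathfrak b$ be the orthogonal complement of $\mathfrak g$ in the Lie algebra of $\hat G$. It commutes with $G$. We say that the data are of *adjoint type* if:

- $V=(\mathfrak g\otimes S)\oplus V_1$ as an orthogonal sum of representations, with $\dim S=4$;
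- on the first summand $G$ acts by the adjoint action, while $\mathfrak b$ and the $J_{ik}$ act on $S$ alone;
- $\mu^{-1}(0)\subset\mathfrak g\otimes S$.

On $\mathfrak g\otimes S$, the Jacobi identity shows that $|\mu(p)|^2$ is a positive multiple of $\sum|[p_a,p_b]|^2$. Hence $X=(\mathfrak t\otimes S)/\mathcal W$, where $\mathfrak t$ is a Cartan subalgebra and $\mathcal W$ is the Weyl group.

With $V_1=0$ and any $G$, this class contains:

- the equations $F_A=\phi\wedge\phi$, $d_A\phi=d_A^*\phi=0$ of flat $G_{\mathbb C}$-connections on 3-manifolds, with $S=\Lambda^0\oplus\Lambda^1$;
- the Vafa–Witten equations, with $S=\Lambda^0\oplus\Lambda^+$;
- the Kapustin–Witten equations $F_A^+=(\phi\wedge\phi)^+$, $(d_A\phi)^-=0$, $d_A^*\phi=0$, with $S=\Lambda^1$.

It also contains the ADHM$_{1,k}$ equations, for which $G=U(k)$ and $X=\operatorname{Sym}^k\mathbb H$ [DW].

**Theorem 1.3 (Singular set).** *In Theorem 1.2, the set $\{u=0\}$ has Hausdorff dimension at most $m-2$. For data of adjoint type, the whole set $Z$ has Hausdorff dimension at most $m-2$. In that case, $u$ lifts locally on $M\setminus Z$ to a smooth $\mathfrak t\otimes S$-valued solution of the linear Dirac equation.*

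We call $q\in\mu^{-1}(0)$ *nondegenerate* if $|\operatorname{grad}W|^2\ge cW$ near $q$ for some $c>0$. This holds when the stabilizer of $q$ is finite. It also holds when $V=\mathfrak g\otimes S$ and the stabilizer is a maximal torus (Remark 7.1).

**Theorem 1.4 (Convergence of the connections).** *Let $m=3$ in Theorem 1.2, and let $\Omega$ be the open set where $u$ is nondegenerate. Then $|F_{A_n}|+|\nabla_{A_n}\Phi_n|$ is locally uniformly bounded in $\Omega$. On each smooth compact subdomain of $\Omega$, and for each $p<\infty$, a subsequence of $(A_n,\Phi_n)$ converges up to gauge, weakly in $W^{1,p}\times W^{2,p}$, to a solution of $D_A\Phi=0$, $\mu(\Phi)=0$.*

For example, a divergent sequence of flat $SL_k(\mathbb C)$-connections as above produces a $k$-valued harmonic 1-form. Suppose its $k$ values are distinct at one point. Since $M\setminus Z$ is connected, Theorem 1.4 then applies outside a closed set of dimension at most one.

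**Remark 1.5.** We do not prove convergence of the connections when $m=4$, or where $u$ is degenerate. In particular, we do not address the secondary limits in the compactness conjecture of [DW]. For data not of adjoint type, we do not estimate the dimension of $Z\setminus\{u=0\}$.

The strategy comes from the work of Soave and Terracini [ST] on partial segregation, which builds on [CTV, NTTV]. They prove uniform Hölder bounds for minimizers with the potential $\beta u_1^2u_2^2u_3^2$, whose zero set is also a cone with non-isolated singularities. In their blow-up analysis the rescaled solution may be unbounded. Its diverging components are separated from the bounded ones, and what remains is excluded by a Liouville theorem derived from a monotonicity formula.

In our setting the diverging components are those fixed by a suitable subgroup of $G$ (Lemma 3.1). They cannot simply be subtracted, since they sweep out a large curved orbit and the connection is not controlled. The main new step, Lemma 3.3, removes them by subtracting an exact gauge-invariant term from the energy flux. Our monotonicity formula is of Pohozaev type, whereas that of [ST] is of Alt–Caffarelli–Friedman type.

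### 1.2. Earlier compactness theorems

Taubes proved the first results of this kind. He treated $PSL_2(\mathbb C)$-connections on 3-manifolds [T1]. In dimension four he treated the Kapustin–Witten and Vafa–Witten equations in rank one [T2, T5], and $U(1)$ systems with several spinors [T4]. He also estimated the dimension of the zero set of the limits [T3]. Haydys and Walpuski [HW] treated several spinors in dimension three.

Walpuski and Zhang [WZ] proved an abstract three-dimensional theorem, under a hypothesis that controls the curvature by its action on the spinor. It covers [T1], [HW] and the ADHM$_{1,2}$ equation. Parker [P] improved the convergence away from the singular set in several of these cases. In all these examples $X$ has an isolated singularity, up to a flat factor.

In higher rank, complex geometry gives results on Kähler manifolds; see He [He]. For flat connections one can also pass to a harmonic map into a building [KS], whose singular set has codimension at least two [BDM]. That route is specific to flat connections, and its Lipschitz estimate corresponds to an $L^\infty$ bound on $\Phi$.

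To our knowledge, Theorem 1.1 is new already for flat $SL_3(\mathbb C)$-connections. Theorems 1.2 and 1.3 appear to be new for the $SU(3)$ Vafa–Witten equations on a general 4-manifold, and for ADHM$_{1,3}$.

### Structure of the paper

Section 2 contains the monotonicity formula. Section 3 contains the blow-up analysis and a Liouville-type theorem. Sections 4–7 prove Theorems 1.1–1.4, in that order.

### Basic notation

**Orbits.** Let $G_q$ be the stabilizer of $q$. Let $N_q$ be the space of $G_q$-fixed vectors in $(\mathfrak gq)^\perp$, and $\Pi_q$ the orthogonal projection onto it. By the slice theorem, every point near $Gq$ has the form $g(q+w)$, with $w\perp\mathfrak gq$ small and unique up to $G_q$. Its distance from $Gq$ is $|w|$. Also $G_{q+w}\subset G_q$, with equality exactly when $w\in N_q$. Thus $g(q+w)\mapsto\Pi_qw$ is a smooth invariant map, which restricts to a chart of the orbit type stratum of $V/G$. There are finitely many orbit types.

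**A priori bounds.** Equation (1.3) gives
$$\tfrac12\Delta|\Phi|^2=\mathbf e+\langle\mathcal R\Phi,\Phi\rangle.\tag{1.5}$$
By the mean value inequality, integration, and Chern–Weil theory when $m=4$,
$$\|\Phi\|_{L^\infty}+\int_M\mathbf e\le C,\qquad\int_M|F_A|^2\le2\beta^2\int_M|\mu(\Phi)|^2+C.\tag{1.6}$$

**Charts.** The *chart at $x_0$* consists of normal coordinates on a ball of fixed radius, with $P$ trivialized by radial parallel transport for a fixed reference lift. There $\nabla_A=d+a+b$. The form $a$ is $\mathfrak g$-valued, while $b$ is $\mathfrak b$-valued, independent of $A$, and $O(|x|)$. We set
$$\nabla=d+a,\qquad\mathcal D=\sum_i\gamma_i\nabla_{\partial_i},\qquad F=da+\tfrac12[a\wedge a],\qquad e=|\nabla\Phi|^2+\beta|\mu(\Phi)|^2,$$
and use the Euclidean metric for these objects. Solutions of (1.2) satisfy
$$|\mathcal D\Phi|\le C|x|(1+|\nabla\Phi|),\quad|F^+-\beta\mu(\Phi)|\le C|x||F|,\quad|e-\mathbf e|\le C|x|(1+\mathbf e).\tag{1.7}$$
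Parallel transport shows that $\mathsf d(\Phi(x),\Phi(y))$ is at most the integral of the tangential part of $\nabla\Phi$, in norm, along $[x,y]$. In particular $|\partial_v\mathsf d(\Phi,q)|\le|\nabla_v\Phi|$ for all $q$ and $v$.

## 2. A monotonicity formula

In Sections 2 and 3, $(a,\Phi)$ is any smooth pair on a closed Euclidean ball, and $\beta>0$. No equation is assumed. We put
$$\theta(r)=r^{2-m}\int_{B_r}e,\qquad\mathfrak d=|\mathcal D\Phi|^2+\beta^{-1}|F-\beta\mu(\Phi)|^2 .$$
The definition of $J_{ik}$ gives, for every $\psi\in V$,
$$\sum_k\langle J_{ik}\psi,\nabla_k\Phi\rangle=\langle\psi,\nabla_i\Phi-\gamma_i^*\mathcal D\Phi\rangle.\tag{2.1}$$
Let $\sigma^{ik}_j=\langle J_{ik}\Phi,\nabla_j\Phi\rangle$ and $\Theta_{ij}=\frac12\sum_k(\partial_j\sigma^{ik}_k-\partial_k\sigma^{ik}_j)$. Expanding and using (2.1), we find
$$\Theta_{ij}=\langle\nabla_i\Phi-\gamma_i^*\mathcal D\Phi,\nabla_j\Phi\rangle+\tfrac12\sum_k\langle\mu_{ik}(\Phi),F_{jk}\rangle.\tag{2.2}$$
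Since $\sigma^{ik}=-\sigma^{ki}$, we also have
$$\operatorname{tr}\Theta=\sum_{i,k}\partial_i\sigma^{ik}_k,\qquad\sum_i\partial_i\Theta_{ij}=\tfrac12\partial_j\operatorname{tr}\Theta.\tag{2.3}$$

**Proposition 2.1 (Perturbed monotonicity formula).** *Writing $\nabla_\nu$ for the radial covariant derivative,*
$$\theta(r)-\theta(r/2)\ge2r^{2-m}\int_{B_r\setminus B_{r/2}}|\nabla_\nu\Phi|^2-Cr^{2-m}\int_{B_r}(e\,\mathfrak d)^{1/2}.$$

*Proof.* By (2.3), the vector field $\sum_j\Theta_{ij}x_j-\frac12x_i\operatorname{tr}\Theta$ has divergence $(1-\frac m2)\operatorname{tr}\Theta$. Hence
$$\frac d{ds}\Big(s^{2-m}\int_{B_s}\operatorname{tr}\Theta\Big)=2s^{2-m}\int_{\partial B_s}\Theta(\nu,\nu).$$
Let $T_{ij}=\langle\nabla_i\Phi,\nabla_j\Phi\rangle+\frac\beta2\sum_k\langle\mu_{ik},\mu_{jk}\rangle$. Then $\operatorname{tr}T=e$ and $T(\nu,\nu)\ge|\nabla_\nu\Phi|^2$. By (2.2), $|\Theta-T|\le C(e\,\mathfrak d)^{1/2}$. Integrate from $r/2$ to $r$. ∎

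For solutions in dimension three, formulas of this type underlie the frequency functions of [T1, HW, WZ].

We shall use the rescalings
$$\tilde\Phi(x)=L^{-1}\Phi(rx),\qquad\tilde a(x)=ra(rx),\qquad\tilde\beta=\beta r^2L^2.\tag{2.4}$$
They multiply each of the densities $e$, $\mathfrak d$ and $\beta^{-1}|F|^2$ by $r^2L^{-2}$.

## 3. A Liouville-type theorem

### 3.1. Large orbits

In this subsection we replace $G$ by its image in $O(V)$, with the operator norm distance. The letter $J$ denotes any of the $J_{ik}$. Note that $|\langle Jp,\xi p\rangle|\le C\|\xi\||\mu(p)|$ for $\xi\in\mathfrak g$.

We call the orbit $Gq$ *$\lambda$-large* if
$$|gq-q|\ge\lambda\operatorname{dist}(g,G_q)\qquad\text{for all }g\in G.$$
This does not depend on the point chosen in the orbit. Every orbit is $\lambda$-large for some $\lambda>0$, because $G/G_q\to V$ is an embedding. The orbit of $tq$ is then $t\lambda$-large for $t>0$.

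**Lemma 3.1 (Diverging and bounded components).** *Given $p_n\in V$, along a subsequence there are $q_n\in V$ and $\lambda_n\to\infty$ such that $Gq_n$ is $\lambda_n$-large and, for some $C$ independent of $n$,*
$$|p_n-q_n|\le C,\qquad|\mu(q_n)|\le|\mu(p_n)|+C .$$

*Proof.* We prove the following claim for every closed subgroup $K\subset G$. After passing to a subsequence and moving each $p_n$ within its $K$-orbit, there is a closed subgroup $H\subset K$ such that $q_n=\int_Hhp_n\,dh$ satisfies
$$|p_n-q_n|\le C,\qquad|kq_n-q_n|\ge\lambda_n\operatorname{dist}(k,H)\quad(k\in K),\qquad\lambda_n\to\infty.$$
Descending chains of closed subgroups terminate, so we may assume the claim for the proper closed subgroups of $K$. We may also discard the $K$-fixed part of $p_n$. If $p_n$ then has a bounded subsequence, take $H=K$.

Otherwise $|p_n|\to\infty$ and, along a subsequence, $p_n/|p_n|\to v$. The stabilizer $K'$ of $v$ in $K$ is a proper subgroup. Replace $p_n$ by a point of $Kp_n$ maximizing $\langle\cdot,v\rangle$. Then still $p_n/|p_n|\to v$, and $p_n\perp\mathfrak kv$. Both properties are preserved by $K'$. The claim for $K'$ therefore provides $H$, $q_n$ and $\lambda_n'\to\infty$, with
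$$q_n\perp\mathfrak kv,\qquad|q_n|\to\infty,\qquad q_n/|q_n|\to v.$$

Every $k$ in a small fixed neighbourhood of $K'$ can be written $k=\exp(\xi)k'$, with $k'\in K'$ and $\xi\in\mathfrak k$ small and orthogonal to $\mathfrak k'$. Then
$$kq_n-q_n=(k'q_n-q_n)+|q_n|\big(\xi v+O(\|\xi\|^2)+o(1)\|\xi\|\big).$$
The first term is orthogonal to $\mathfrak kv$, and $|\xi v|\ge c\|\xi\|$. For large $n$ it follows that $|q_n|\|\xi\|\le C|kq_n-q_n|$, and then that $|k'q_n-q_n|\le C|kq_n-q_n|$. Thus
$$\operatorname{dist}(k,H)\le\|\xi\|+\operatorname{dist}(k',H)\le C\big(|q_n|^{-1}+1/\lambda_n'\big)|kq_n-q_n|.$$
Outside that neighbourhood, $|kq_n-q_n|\ge c|q_n|$, while $\operatorname{dist}(k,H)\le2$. This proves the claim.

Take $K=G$. Since $\mu$ is quadratic and $h(p_n-q_n)$ has mean zero over $H$,
$$\int_H\mu(hp_n)\,dh=\mu(q_n)+\int_H\mu(h(p_n-q_n))\,dh.$$
This bounds $\mu(q_n)$. Finally, move $p_n$ and $q_n$ back by the same element of $G$. ∎

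**Lemma 3.2.** *There is $C$ such that, for all $p\in V$ and $g\in G$,*
$$|\langle Jp,gp\rangle|\le C\big(|gp-p|^2+|\mu(p)|\big).$$

*Proof.* The inequality is invariant under $(p,g)\mapsto(hp,hgh^{-1})$. Fix $g_0\in G$. The map $(h,\xi)\mapsto hg_0\exp(\xi)h^{-1}$, with $\xi\in\ker(\operatorname{Ad}_{g_0}-1)$, is a submersion at $(1,0)$. By compactness of $G$, it suffices to treat $g=g_0\exp\xi$, with $\xi$ small and commuting with $g_0$.

Write $p=p_0+p_1$, with $p_0\in\ker(g_0-1)$ and $p_1$ orthogonal to this kernel. The splitting is preserved by $J$, $\xi$ and $g$. For small $\xi$,
$$|p_1|+|\xi p_0|\le C|gp-p|.$$
Write $\exp\xi=1+\xi+\xi Q\xi$ with $Q$ bounded. Since $\langle Jp_0,p_0\rangle=0$,
$$\langle Jp_0,gp_0\rangle-\langle Jp_0,\xi p_0\rangle=-\langle J\xi p_0,Q\xi p_0\rangle.$$
Hence $|\langle Jp,gp\rangle-\langle Jp,\xi p\rangle|\le C(|\xi p_0|^2+|p_1|^2)$, and the lemma follows. ∎

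**Lemma 3.3 (Invariant approximate primitive).** *Let $O=Gq$ be $\lambda$-large, with $|\mu(q)|\le\lambda^2$. There is a smooth $G$-invariant function $f$ on $V$ such that*
$$|\operatorname{grad}f(p)-J\pi|\le\frac C\lambda\big(|p-\pi|^2+|\mu(p)|+|\mu(q)|\big)\tag{3.1}$$
*for every $p\in V$ and every point $\pi\in O$ nearest to $p$. The constant depends only on the algebraic data.*

*Proof.* By scaling we may take $\lambda=1$. Put $\rho=\operatorname{dist}(\cdot,O)$.

*Step 1) Near the orbit.* Let $q'\in O$ with $|q'-q|$ small. Largeness gives $q'=\exp(\xi)q$ with $\|\xi\|\le C|q'-q|$. Then $|\xi q|\le2|q'-q|$, and so
$$|q'-q-\xi q|\le C|q'-q|^2.$$
Letting $q'\to q$ along a curve, we see that every $w\in T_qO$ equals $\xi q$ for some $\xi$ with $\|\xi\|\le C|w|$. We also get $\operatorname{dist}(q'-q,T_qO)\le C|q'-q|^2$, which is trivial when $|q'-q|$ is not small. Both facts hold at every point of $O$.

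By Federer's criterion [F, Theorem 4.18], the last inequality gives $O$ reach at least $1/(2C)$. Hence, for a uniform $c_0>0$, the nearest point projection $\pi$ is smooth and equivariant on $\{\rho\le2c_0\}$, with $\|d\pi\|\le2$ [F, Theorem 4.8].

On this set define $f_0(p)=\langle J\pi(p),p\rangle$. For $v\in V$, write $d\pi(v)=\xi\pi$ with $\|\xi\|\le C|v|$. Then $df_0(v)-\langle J\pi,v\rangle=\langle J\xi\pi,p\rangle$. Since $J\xi$ is symmetric,
$$2\langle J\xi\pi,p\rangle=\langle J\xi p,p\rangle+\langle J\xi\pi,\pi\rangle-\langle J\xi(p-\pi),p-\pi\rangle.$$
So $f_0$ satisfies (3.1).

*Step 2) Far from the orbit.* We use a Whitney-type extension by weighted averages. Let $\omega$ be the invariant probability measure on $O$, and let $k=\dim V+2$. Let $\omega_p$ be the probability measure proportional to $(1+|p-y|^2)^{-k}d\omega(y)$. The function
$$f_1(p)=\int_O\langle Jy,p\rangle\,d\omega_p(y)$$
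is smooth and invariant.

Fix $p$ and a nearest point $\pi$, and put $D=1+\rho(p)$. Balls of equal radius centred on $O$ have equal $\omega$-measure. A covering argument therefore gives
$$\omega(B_{tD}(\pi))\le(Ct)^{\dim V}\omega(B_D(\pi)),\qquad t\ge1.$$
On $O$, the quantities $1+|p-y|^2$ and $(D+|y-\pi|)^2$ are comparable. Summing over dyadic annuli, we obtain
$$\int_O(D+|y-\pi|)^2\,d\omega_p(y)\le CD^2.$$
By Lemma 3.2 and $|\mu(q)|\le1$,
$$|\langle J(y-\pi),p\rangle|\le|\langle J(y-\pi),p-\pi\rangle|+|\langle Jy,\pi\rangle|\le C(D+|y-\pi|)^2.$$
Thus $|f_1(p)-\langle J\pi,p\rangle|\le CD^2$.

The vector $\ell(y)=\operatorname{grad}_p\log(d\omega_p/d\omega)(y)$ is bounded by $C/D$ and has $\omega_p$-mean zero. Hence
$$|\operatorname{grad}f_1(p)-J\pi|=\Big|\int_O\big(J(y-\pi)+\langle J(y-\pi),p\rangle\,\ell(y)\big)d\omega_p\Big|\le CD.$$

*Step 3) Gluing.* Take a cutoff $\chi$ equal to $1$ on $[0,c_0]$ and supported in $[0,2c_0)$. Set $f=\chi(\rho)f_0+(1-\chi(\rho))f_1$. Where $\rho\ge c_0$ we have $D\le C\rho^2$, and in the transition region $|f_0-f_1|\le C$. This proves (3.1). ∎

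### 3.2. Blow-up analysis

A *blow-up sequence* is a sequence $(a_n,\Phi_n,\beta_n)$ on $\overline{B_1}$ such that
$$\beta_n\ge1,\qquad\sup_n\int_{B_1}e_n<\infty,\qquad\int_{B_1}|\mathcal D\Phi_n|^2+\beta_n^{-1}|F_n^+-\beta_n\mu(\Phi_n)|^2\to0.$$
No bound on $\Phi_n$ is required. We call $q_n\in V$ *admissible centres* if:

- $Gq_n$ is $\lambda_n$-large, with $\lambda_n\to\infty$;
- $\mu(q_n)$ is bounded;
- $\rho_n=\mathsf d(\Phi_n,q_n)$ is bounded in $L^2(B_1)$, and hence in $H^1(B_1)$.

**Proposition 3.4.** *Every blow-up sequence has admissible centres along a subsequence. For any admissible centres, if $\rho_n\rightharpoonup\rho$ in $H^1$ and $e_n\,dx\rightharpoonup\mathsf m$, then*
$$\tfrac12\Delta\rho^2=\mathsf m\qquad\text{in }B_1.$$

*Proof.* Integration along segments gives
$$\iint_{B_1\times B_1}\mathsf d(\Phi_n(x),\Phi_n(y))^2\le C\int_{B_1}|\nabla\Phi_n|^2.$$
Also $\mu(\Phi_n)$ is bounded in $L^2$. So for a suitable $y_n$, the point $p_n=\Phi_n(y_n)$ satisfies $\int\mathsf d(\Phi_n,p_n)^2+|\mu(p_n)|^2\le C$. Lemma 3.1 now gives admissible centres.

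Let $q_n$ be any admissible centres. For large $n$, let $f_{ik}=-f_{ki}$ be given by Lemma 3.3 for $J_{ik}$ and $Gq_n$. Antisymmetry gives $\sum\partial_i\partial_kf_{ik}(\Phi_n)=0$. Invariance gives $\partial_kf_{ik}(\Phi_n)=\langle\operatorname{grad}f_{ik}(\Phi_n),\nabla_k\Phi_n\rangle$. By (2.3), $\operatorname{tr}\Theta_n=\operatorname{div}Y_n$, where
$$Y_{n,i}=\sum_k\langle J_{ik}\Phi_n-\operatorname{grad}f_{ik}(\Phi_n),\nabla_k\Phi_n\rangle.$$

Let $x$ be a point of differentiability of $\rho_n$, and let $\pi\in Gq_n$ be nearest to $\Phi_n(x)$. The function $|\Phi_n-\pi|^2$ touches $\rho_n^2$ from above at $x$, and $\Phi_n(x)-\pi\perp\mathfrak g\Phi_n(x)$. Hence $\rho_n\partial_i\rho_n=\langle\Phi_n-\pi,\nabla_i\Phi_n\rangle$ at $x$. From (2.1) and (3.1),
$$|Y_n-\rho_n\,d\rho_n|\le C\rho_n|\mathcal D\Phi_n|+\frac C{\lambda_n}\big(\rho_n^2+|\mu(\Phi_n)|+1\big)|\nabla\Phi_n|.$$
Since $m\le4$, $\rho_n$ is bounded in $L^4$, so the right side tends to zero in $L^1$. By (2.2),
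$$\operatorname{tr}\Theta_n-e_n=-|\mathcal D\Phi_n|^2+\langle\mu(\Phi_n),F_n^+-\beta_n\mu(\Phi_n)\rangle\to0\quad\text{in }L^1.$$
Passing to the limit gives $\mathsf m=\operatorname{div}(\rho\,d\rho)$. ∎

Consequently, a blow-up limit that is homogeneous of degree zero carries no energy. We need this in quantitative form.

**Theorem 3.5 (Quantitative Liouville theorem).** *There is $\delta\in(0,\frac12)$, depending only on the algebraic data, with the following property. If*
$$\beta r^2\theta(r)\ge1\qquad\text{and}\qquad r^{2-m}\int_{B_r}\mathfrak d\le\delta\,\theta(r),$$
*then $\theta(r/2)\le(1-\delta)\theta(r)$.*

*Proof.* Suppose this fails for a sequence $\delta_n\to0$. Rescale by (2.4) with $L^2=\theta(r)$. We obtain a blow-up sequence with
$$\theta_n(1)=1,\qquad\theta_n(1/2)\ge1-\delta_n,\qquad\int_{B_1}\mathfrak d_n\to0.$$
Take $\rho$ and $\mathsf m$ as in Proposition 3.4. By Proposition 2.1, $\nabla_\nu\Phi_n\to0$ in $L^2(B_1\setminus B_{1/2})$, so $\partial_\nu\rho=0$ there. Let $\eta\ge0$ be a radial cutoff in $B_1$, equal to $1$ on $B_{3/4}$. Then
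$$2^{2-m}\le\int\eta\,d\mathsf m=-\int\rho\,\partial_\nu\rho\,\partial_\nu\eta=0,$$
a contradiction. ∎

We define $\kappa\in(0,1)$ by $2^{-\kappa}=1-\delta$, and set $\alpha=\kappa/24$.

## 4. Proof of Theorem 1.1

Work in the chart at an arbitrary point. Since $m=3$, (1.7) gives $\mathfrak d\le C|x|^2(1+e)$. We prove three estimates for $r\le r_1$, where $r_1$ is small and depends only on the data.

*Large scales.* If $\theta(r)\ge r^2+(\beta r^2)^{-1}$, then Theorem 3.5 applies. In any case $\theta(r/2)\le2\theta(r)$. Hence
$$\theta(r/2)\le(1-\delta)\theta(r)+2r^2+2(\beta r^2)^{-1}.$$
Iterating from $r_1$ and using (1.6), we get
$$\theta(r)\le Cr^\kappa+C(\beta r^2)^{-1}.\tag{4.1}$$

*Intermediate scales.* Proposition 2.1 gives $\theta(r/2)\le(1+Cr)\theta(r)+Cr^3$. Therefore
$$\theta(r)\le C\big(\theta(s)+s^3\big)\qquad\text{for }r\le s\le r_1.\tag{4.2}$$

*Small scales.* We have $|F|\le C\beta$, so $|a|\le C\beta$ in radial gauge. The interior $W^{1,6}$ estimate for the Dirac operator of $d+b$ gives $\|\nabla\Phi\|_{L^6(B_{r_1})}\le C(1+\beta)$. By Hölder's inequality,
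$$\theta(r)\le C(1+\beta)^2r.\tag{4.3}$$

If $\beta\le r_1^{-3}$, then (4.3) gives $\theta(r)\le Cr$. Otherwise there are three ranges.

- For $r\ge\beta^{-1/3}$, (4.1) gives $\theta(r)\le Cr^\kappa$.
- For $\beta^{-4}\le r\le\beta^{-1/3}$, (4.2) gives $\theta(r)\le C\beta^{-\kappa/3}\le Cr^{\kappa/12}$.
- For $r\le\beta^{-4}$, (4.3) gives $\theta(r)\le Cr^{1/2}$.

Thus $\theta(r)\le Cr^{2\alpha}$ in all cases, and the energy bound follows from (1.7). By Morrey's lemma, the functions $\mathsf d(\Phi,q)$ are $\alpha$-Hölder in each chart, uniformly in $q$. Choosing $q=\Phi(y)$ completes the proof. ∎

## 5. Proof of Theorem 1.2

We pass to subsequences without further comment.

### 5.1. The weak limit

Let $h_1,\dots,h_l$ generate the $G$-invariant polynomials on $V$. They separate orbits, and in each chart the functions $h_j(\Phi_n)$ are bounded in $H^1$. Hence $[\Phi_n]$ converges almost everywhere to some $u$. By (1.6), the convergence holds in every $L^p$ with $p<\infty$, $\|u\|_{L^2}=1$, and $u$ takes values in $\mathbf X$.

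Choose a measurable lift $\Phi$ of $u$, and measurable gauge transformations $g_n$ with $g_n\Phi_n\to\Phi$ almost everywhere. The $g_n$ will never be differentiated. We may assume that
$$g_n\nabla_{A_n}\Phi_n\rightharpoonup\Xi,\qquad|\nabla_{A_n}\Phi_n|\rightharpoonup\zeta\qquad\text{in }L^2.$$
Then $\sum\gamma_i\Xi_i=0$. In a chart, for every smooth invariant function $h$ and every $q\in V$,
$$d(h(u))=\langle\operatorname{grad}h(\Phi),\Xi-b\Phi\rangle,\qquad|d\,\mathsf d(u,q)|\le C(1+\zeta).\tag{5.1}$$

Fix a finite atlas. At almost every $x_0$, the functions $h_j(u)$ are approximately differentiable, with differentials given by (5.1). By Schwarz's theorem [Sch], any smooth function of $(x,p)$ that is invariant in $p$ is a smooth function of $x,h_1,\dots,h_l$. The chain rule therefore extends this property to every smooth invariant function in every chart. In particular it holds in the chart at $x_0$, where $b(0)=0$.

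Almost every $x_0$ is also a density point of the set where $u$ has the orbit type of $q=\Phi(x_0)$. Apply the preceding observation to the map $g(q+w)\mapsto\Pi_qw$. On a set of density one at $x_0$ we obtain $u(x)=G(q+w(x))$, where
$$w(x)=\nabla u(x_0)x+o(|x|),\qquad\nabla u(x_0):=\Pi_q\Xi(x_0).\tag{5.2}$$
This defines the approximate covariant derivative, and shows that $|\nabla u|\le|\Xi|$.

### 5.2. No loss of energy

By (1.6), we may assume that, as finite measures,
$$\mathbf e_n\,d\mathrm{vol}\rightharpoonup\mathsf m,\qquad(1+\mathbf e_n+\beta_n^{-1}|F_{A_n}|^2)\,d\mathrm{vol}\rightharpoonup\tau.$$

**Lemma 5.1.** $\mathsf m=|\nabla u|^2\,d\mathrm{vol}$.

*Proof.* *Step 1) A diagonal construction.* Fix $x_0$ and use its chart. Suppose that $r_k\to0$ and $L_k>0$ satisfy
$$\tau(\overline{B_{r_k}})\le CL_k^2r_k^{m-2}.$$
Let $u_k=L_k^{-1}u(r_k\,\cdot)$. Let $\tilde{\mathsf m}$ be a weak limit in $B_1$ of the images of $L_k^{-2}r_k^{2-m}\mathsf m$ under $x\mapsto x/r_k$.

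Rescale the $n(k)$-th solution by (2.4) with parameters $r_k,L_k$. If $n(k)$ is large enough, then $\tilde\beta_k\ge1$ and the rescaled energies are bounded. By (1.7), the error integral in the definition of a blow-up sequence is $O(r_k^2)$. Increasing $n(k)$ further, we obtain a blow-up sequence with
$$\tilde e_k\,dx\rightharpoonup\tilde{\mathsf m},\qquad\mathsf d(\tilde\Phi_k,u_k)\to0\quad\text{in }L^2(B_1).$$

*Step 2) The absolutely continuous part.* At almost every $x_0$ we may take $L_k=r_k$. Then $\tilde{\mathsf m}=\vartheta\,dx$, where $\vartheta$ is the density of $\mathsf m$ at $x_0$.

Let $q_k=\Phi(x_0)/r_k$. Then $\mu(q_k)=0$, and $Gq_k$ is $(\lambda/r_k)$-large for some $\lambda>0$. By (5.2), $\mathsf d(\tilde\Phi_k,q_k)\to|\nabla u(x_0)x|$ in measure. These functions have gradients bounded in $L^2$, so they are bounded in $H^1$, and the centres are admissible. Proposition 3.4 gives
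$$\vartheta=\tfrac12\Delta|\nabla u(x_0)x|^2=|\nabla u(x_0)|^2.$$

*Step 3) The singular part.* Suppose that it is nonzero. By differentiation of measures, there is a point $x_0$ at which, as $r\to0$,
$$\tau(\overline{B_r})\le C\,\mathsf m(\overline{B_r}),\qquad\int_{B_r}(1+\zeta^2)=o\big(\mathsf m(\overline{B_r})\big).$$
In particular $r^{-m}\mathsf m(\overline{B_r})\to\infty$. So there are $r_k\to0$ with $\mathsf m(\overline{B_{r_k}})\le2^m\mathsf m(\overline{B_{r_k/2}})$.

Take $L_k^2=r_k^{2-m}\mathsf m(\overline{B_{r_k}})$. Then $\tilde{\mathsf m}\ne0$. For any admissible centres $q_k$, (5.1) shows that the gradients of $\mathsf d(u_k,q_k)$ tend to zero in $L^2$. Thus the function $\rho$ of Proposition 3.4 is constant, and $\tilde{\mathsf m}=0$. This is a contradiction. ∎

### 5.3. Conclusion of the proof

By Lemma 5.1,
$$\lim\int_M\mathbf e_n=\int_M|\nabla u|^2\le\int_M|\Xi|^2\le\liminf\int_M|\nabla_{A_n}\Phi_n|^2.$$
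All these quantities are therefore equal. It follows that $\Xi=\nabla u$, that the convergence to $\Xi$ is strong, and that $\beta_n\int|\mu(\Phi_n)|^2\to0$. By (1.6), also $\beta_n^{-1}\int|F_{A_n}|^2\to0$. This proves (ii), and gives (1.4) almost everywhere.

In the chart at any point, $\theta_n(r)\to\theta_\infty(r):=r^{2-m}\int_{B_r}|\Xi-b\Phi|^2$. By (ii) and (1.7),
$$\limsup_n\,r^{2-m}\int_{B_r}\mathfrak d_n\le Cr^2\big(\theta_\infty(r)+r^2\big).$$
If $r$ is small and $\theta_\infty(r)\ge r^2$, then Theorem 3.5 applies for large $n$. Hence, for all small $r$,
$$\theta_\infty(r/2)\le(1-\delta)\theta_\infty(r)+4r^2.$$
This gives $\theta_\infty(r)\le Cr^\kappa$, uniformly in the centre. Since now $\zeta=|\Xi|$, (5.1) and Morrey's lemma show that $u$ has an $\alpha$-Hölder representative. For $m=3$, uniform convergence follows from Theorem 1.1. This proves (i).

Every nonempty open set contains a point where the stabilizer of $u$ is minimal up to conjugacy. By continuity and the slice theorem, the orbit type is constant near that point. So the closed set $Z$ is nowhere dense.

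Near a point of $M\setminus Z$, $u$ is a $C^{0,\alpha}\cap H^1$ map into one stratum. There (1.4) reads $\nabla_1u+\sum_{k>1}J_{1k}\nabla_ku=0$. In coordinates on the stratum this is a first order elliptic system, with coefficients smooth in $(x,u)$. Linear elliptic regularity gives $u\in C^{1,\alpha}$, and bootstrapping gives smoothness. ∎

## 6. Proof of Theorem 1.3

### 6.1. Identities for the limit

For a solution of (1.2), write $\nabla_i$ for $\nabla_A$ in an orthonormal frame, and let $F^b$ be the $\mathfrak b$-component of the curvature. Repeated indices are summed in this paragraph. We have
$$\langle\nabla_j\mu_{ik},\xi\rangle=2\langle J_{ik}\nabla_j\Phi,\xi\Phi\rangle,\qquad\nabla_i\Phi=-J_{ik}\nabla_k\Phi,\qquad\nabla_i\nabla_i\Phi=-\tfrac12J_{ik}F_{ik}\Phi+\mathcal R\Phi.$$
Commuting derivatives, we obtain
$$\begin{aligned}\nabla_i\langle\nabla_i\Phi,\nabla_j\Phi\rangle-\tfrac12\nabla_j|\nabla\Phi|^2={}&\tfrac14\langle\nabla_j\mu_{ik},F_{ik}\rangle-\tfrac12\langle\nabla_i\mu_{ik},F_{jk}\rangle\\&+\langle\mathcal R\Phi,\nabla_j\Phi\rangle+\langle\nabla_i\Phi,F^b_{ij}\Phi\rangle.\end{aligned}$$
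By the Bianchi identity, the first two terms on the right equal
$$\tfrac14\nabla_j\langle\mu_{ik},F_{ik}\rangle-\tfrac12\nabla_i\langle\mu_{ik},F_{jk}\rangle.$$
Along our sequence they tend to zero as distributions, by Theorem 1.2(ii).

Return to the limit pair $(\Phi,\Xi)$, and set $T_{ij}=\langle\Xi_i,\Xi_j\rangle$ and $E=\operatorname{tr}T$. Passing to the limit here and in (1.5) gives
$$\tfrac12\Delta|\Phi|^2=E+\langle\mathcal R\Phi,\Phi\rangle,\qquad\big(\operatorname{div}T-\tfrac12dE\big)_j=\langle\mathcal R\Phi,\Xi_j\rangle+\sum_i\langle\Xi_i,F^b_{ij}\Phi\rangle.\tag{6.1}$$
In every orthonormal frame, $\sum\gamma_i\Xi_i=0$ implies $|\Xi_1|^2\le(m-1)\sum_{i>1}|\Xi_i|^2$. Hence $T\le\frac{m-1}mE\,\mathrm{Id}$.

### 6.2. Dimension reduction

The next argument combines Almgren's frequency function with Federer's reduction, as in [T3, DLS].

**Proposition 6.1.** *Let $U\subset M$ be open and connected. Let $0\le\rho\in C^{0,\alpha}\cap H^1(U)$ with $\rho\not\equiv0$. Let $T$ be an integrable symmetric tensor with trace $E$. Assume that*

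*(a) $d\rho\otimes d\rho\le T\le\frac{m-1}mE\,\mathrm{Id}$;*

*(b) $|\frac12\Delta\rho^2-E|\le C\rho^2$;*

*(c) $|\operatorname{div}T-\frac12dE|\le C(E+\rho^2)$.*

*Then $\{\rho=0\}$ has Hausdorff dimension at most $m-2$.*

*Proof.* *Step 1) Frequency.* On small geodesic balls about $y$, put
$$H(r)=r^{1-m}\int_{\partial B_r}\rho^2,\qquad D(r)=r^{2-m}\int_{B_r}E,\qquad I(r)=r^{2-m}\int_{\partial B_r}\rho\,\partial_\nu\rho.$$
By (b), $H'(r)\ge-Cr\sup_{s\le r}H(s)$, so $H(s)\le2H(r)$ for small $s\le r$. Integrating (b), and testing (c) with radial vector fields, we then get for almost every $r$
$$I=D+O(r^2H),\qquad H'=\frac{2D}r+O(rH),\qquad D'=2r^{2-m}\int_{\partial B_r}T(\nu,\nu)+O(D+r^2H).$$
By (a) and the Cauchy–Schwarz inequality,
$$r^{2-m}\int_{\partial B_r}T(\nu,\nu)\ge\frac{I^2}{rH}.\tag{6.2}$$
So, where $H>0$, the frequency $\mathcal N(y,r)=D/H$ satisfies
$$\mathcal N'\ge-C(\mathcal N+1),\qquad H'/H=2\mathcal N/r+O(r).$$
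In particular, if $H(r)>0$, then $H(s)>0$ for all $s<r$. Since $U$ is connected, $\rho$ vanishes on no open set, and $H$ is always positive. The limit $\mathcal N(y,0^+)$ exists. At a zero of $\rho$ we have $H\le Cr^{2\alpha}$, and therefore
$$\{\rho=0\}\subset\Sigma:=\{y:\mathcal N(y,0^+)\ge\alpha\}.$$

*Step 2) Tangents.* Let $\mathcal C$ be the class of pairs $(\rho,T)$ on $\mathbb R^m$ that satisfy (a)–(c) with $C=0$, where $0\le\rho\in H^1_{\rm loc}$, $\rho\not\equiv0$, and $T$ is a Radon measure. For these pairs the computation of Step 1, with $D'$ a measure, shows that $\mathcal N(y,\cdot)$ is nondecreasing. If it is constant, equality holds in (6.2). Then $\rho$ is homogeneous about $y$, and
$$T(x-y,x-y)=\big((x-y)\cdot d\rho\big)^2dx.\tag{6.3}$$

Consider the original pair, or a pair in $\mathcal C$. The frequency bound makes the rescalings $\rho(y+r\,\cdot)/H(r)^{1/2}$ locally bounded in $H^1$, and gives local mass bounds for the rescaled tensors. As $r\to0$, they subconverge to a pair in $\mathcal C$, which we call a tangent at $y$. It is nontrivial by compactness of the trace, and its frequency about the origin is constant, equal to $\mathcal N(y,0^+)$. By almost monotonicity, limits of points of the rescaled sets $\Sigma$ lie in the set $\Sigma$ of the tangent.

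*Step 3) Reduction.* Suppose that $\mathcal H^s(\Sigma)>0$ for some $s>m-2$. At $\mathcal H^s$-almost every point of $\Sigma$, the upper density of the Hausdorff content $\mathcal H^s_\infty$ of $\Sigma$ is positive. Content is upper semicontinuous under convergence of compact sets. So a tangent at such a point again has $\mathcal H^s(\Sigma)>0$.

Suppose a homogeneous $\rho$ with this property is invariant along a subspace of dimension $j\le m-2$. We can choose such a density point $y$ outside that subspace. By Euler's identity, a tangent at $y$ is invariant also along $y$. Iterating, we reach a homogeneous $\rho$ of degree at least $\alpha$ that is invariant along a hyperplane $\Lambda$.

In $\mathcal C$ the frequency is determined by $\rho$, so (6.3) holds for every $y\in\Lambda$. Dividing by $|y|^2$ and letting $y\to\infty$, we get $T(v,v)=0$ for all $v\in\Lambda$. Now (a) gives $E\le\frac{m-1}mE$. Hence $E=0$, which contradicts $\mathcal N\ge\alpha$. ∎

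### 6.3. Conclusion of the proof

By (6.1), Proposition 6.1 applies to $\rho=|u|$ on $M$. This proves the first assertion.

For data of adjoint type we subtract a smooth part, as one subtracts the average of a multivalued function in Almgren's theory [DLS]. Fix $x_0$ and a lift $q\in\mathfrak t\otimes S$ of $u(x_0)$. On a small ball about $x_0$, choose the measurable lift $\Phi$ in $\mathfrak t\otimes S$ and close to $q$.

Each stabilizer $G_{\Phi(x)}$ contains the maximal torus, and $u$ takes values in $(\mathfrak g\otimes S)/G$. By (5.2), $\Xi=\nabla u$ therefore takes values in $\mathfrak t\otimes S$.

Let $\mathfrak z\subset\mathfrak t$ be the subspace of $\mathfrak g$ fixed by $G_q$. Split $\Phi=\Phi'+\Phi''$ and $\Xi=\Xi'+\Xi''$ according to $\mathfrak t=\mathfrak z\oplus\mathfrak z^\perp$. Since $\mathfrak t\otimes S\perp\mathfrak gq$, the invariant map $g(q+w)\mapsto\Pi_qw$ takes the value $\Phi'-q$ at $\Phi$, and it is affine along $\mathfrak t\otimes S$. By (5.1), $\Phi'\in H^1$ and $(d+b)\Phi'=\Xi'$.

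The operators $J_{ik}$, $\mathcal R$ and $F^b$ act on $S$ alone, so they preserve the splitting. Thus $\Phi'$ solves the linear Dirac equation and is smooth. The computation of Subsection 6.1, with $a=0$, shows that $(\Phi',\Xi')$ satisfies (6.1). By subtraction, so does $(\Phi'',\Xi'')$. Also $\sum\gamma_i\Xi_i''=0$.

The function $\rho=|\Phi''|$ is a Lipschitz function of $u$, namely $|w-\Pi_qw|$, and $\rho\,d\rho=\langle\Phi'',\Xi''\rangle$. Hence (a)–(c) hold for $\rho$ and $T_{ij}=\langle\Xi_i'',\Xi_j''\rangle$. The zeros of $\rho$ are exactly the nearby points where $u$ has the same orbit type as at $x_0$.

If $x_0\notin Z$, then $\rho=0$ near $x_0$, and $\Phi'$ is the required smooth lift. If $x_0\in Z$, then $\rho\not\equiv0$, so its zero set has dimension at most $m-2$. Thus the points of $Z$ of any one orbit type form a set which locally has dimension at most $m-2$. There are finitely many types, and the theorem follows. ∎

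## 7. Proof of Theorem 1.4

The argument is a variant of the estimate of Chen and Struwe [CS] for penalized harmonic maps. Let $\overline B\subset\Omega$ be a closed ball, and put $w_n=|\mu(\Phi_n)|$. Since $[\Phi_n]\to u$ uniformly, we have $w_n\to0$ uniformly, and $|\operatorname{grad}W(\Phi_n)|^2\ge cw_n^2$ on $\overline B$ for large $n$. As $\operatorname{Hess}W\ge-C|\mu|$, equation (1.3) gives
$$\Delta w_n^2\ge c\beta_nw_n^2-Cw_n\big(1+|\nabla_{A_n}\Phi_n|^2\big).\tag{7.1}$$

Let $s_n=|\nabla_{A_n}\Phi_n|+|F_{A_n}|^{1/2}$. Suppose that the maximum of $\operatorname{dist}(x,\partial B)s_n(x)$ over $\overline B$, attained at $x_n$, tends to infinity. Rescale about $x_n$ by (2.4), with $r_n=1/s_n(x_n)\to0$ and $L=1$. Then $\tilde s_n(0)=1$ and $\tilde s_n\le2$ on $B_1$.

On a smaller fixed ball, Uhlenbeck's gauge [U] makes the connections bounded in $W^{1,6}$. By the Dirac equation, the spinors are then locally bounded in $W^{2,6}$. So the functions $|\nabla\tilde\Phi_n|$ are equicontinuous on a fixed ball $B'$ about the origin. By Theorem 1.1, their $L^2$ norms are $O(r_n^\alpha)$. Hence they tend to zero uniformly on $B'$, and (7.1) becomes
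$$\Delta\tilde w_n^2\ge c\tilde\beta_n\tilde w_n^2-o(1)\tilde w_n\qquad\text{in }B'.$$

Let $\eta$ be a cutoff in $B'$ with $\eta(0)=1$. At a positive maximum of $\eta^4\tilde w_n^2$, we have $\eta^4\Delta\tilde w_n^2\le C\eta^2\tilde w_n^2$. At that point,
$$c\tilde\beta_n\eta^2\tilde w_n\le C\tilde w_n+o(1)\to0.$$
It follows that $|\tilde F_n(0)|=\tilde\beta_n\tilde w_n(0)\to0$. This contradicts $\tilde s_n(0)=1$.

Thus $s_n$ is locally bounded in $\Omega$. By Uhlenbeck's compactness theorem [U], connections with curvature bounded in $L^p$, $p>3$, on a smooth compact domain subconverge weakly in $W^{1,p}$ up to gauge. The Dirac equation then bounds the spinors in $W^{2,p}$ on smaller domains, and the equations $D_A\Phi=0$, $\mu(\Phi)=0$ hold in the limit. ∎

**Remark 7.1.** We verify the two examples of nondegenerate points. Let $I_1,I_2,I_3$ be the complex structures spanning the $J_{ik}$. If $\mu(q)=0$, the spaces $\mathfrak gq$, $I_1\mathfrak gq$, $I_2\mathfrak gq$, $I_3\mathfrak gq$ are mutually orthogonal, and the image of $d\mu_q^*$ is $Q=\bigoplus_aI_a\mathfrak gq$.

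If $G_q$ is finite, then $d\mu^*$ is injective near $q$. Nondegeneracy follows from $\operatorname{grad}W=2\,d\mu^*\mu$.

Suppose instead that $V=\mathfrak g\otimes S$ and $G_q$ is the maximal torus. A dimension count gives $(\mathfrak gq)^\perp=(\mathfrak t\otimes S)\oplus Q$. So points near $q$ are conjugate to $t+v$, with $t\in\mathfrak t\otimes S$ near $q$ and $v\in Q$ small. There $|d\mu_tv|\ge c|v|$, and
$$W=|d\mu_tv|^2+O(|v|^3),\qquad dW(v)=2|d\mu_tv|^2+O(|v|^3).$$
Hence $|\operatorname{grad}W|\ge c|v|\ge c'W^{1/2}$.
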